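\documentclass[english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsthm}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Fq}{\mathbb{F}_{q}}
\newcommand{\Fqbar}{\overline{\mathbb{F}}_{q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ba}{\mathbf{a}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator*{\Avg}{Avg}

\begin{document}

\title[Ordinarity and vanishing of the $\mu$-invariant]{Ordinarity and vanishing of the $\mu$-invariant for most elliptic curves over some global function fields}
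\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We estimate the average size of the kernel of Frobenius on the coherent
cohomology of elliptic surfaces over a fixed curve over $\Fq$, uniformly in the
height. If $q$ is odd and large in terms of the characteristic and the genus of
the curve, we deduce that in every sufficiently large height a proportion at
least $1-2/q$ of the elliptic curves over its function field have an ordinary
$L$-function and vanishing Iwasawa $\mu$-invariant.
\end{abstract}

\maketitle

\section{Introduction}

A well-known conjecture of Greenberg \cite[Conj.~1.11]{Gre} predicts that an
elliptic curve over $\mathbb{Q}$ with good ordinary reduction at $p$ is isogenous
to one whose Selmer group over the cyclotomic $\mathbb{Z}_{p}$-extension has
$\mu$-invariant zero. Now let $K$ be the function field of a curve $C$ over
$\Fq$, where $q$ is a power of $p$, and let $E$ be an elliptic curve over $K$.
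The role of the cyclotomic tower is played by the constant
$\mathbb{Z}_{p}$-extension of $K$. By a theorem of Ochiai and Trihan \cite{OT},
the dual of the $p^{\infty}$-Selmer group of $E$ over this extension is a
finitely generated torsion module over the Iwasawa algebra, so it has an
invariant $\mu(E)\geq0$. In this setting $\mu$ can be positive throughout an
isogeny class, and the problem is to decide how often it vanishes.

The work of Ulmer \cite{Ulm} and of Lai, Longhi, Suzuki, Tan and Trihan
\cite{LLSTT} turns this into a question about slopes. They identify $\mu(E)$ with
the dimension of the Tate--Shafarevich group, viewed as a group scheme, and
compute it from the Newton polygon of the $L$-function of $E$. In particular
$\mu(E)=0$ if this polygon is as low as possible, in which case we call the
$L$-function ordinary. It is also shown in \cite{LLSTT} that $\mu$ vanishes on a
dense open subset of the moduli space of elliptic surfaces of large height $n$.
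This settles the question when $n$ is fixed and $q\rightarrow\infty$. It gives no
positive proportion over a fixed field $K$, because the complexity of the
exceptional set grows with $n$. For instance, the non-ordinary locus is cut out
by a determinant of degree proportional to $n$, and a hypersurface of such degree
could contain every $\Fq$-point once $n$ is large compared with $q$.

The same difficulty is familiar for curves. Cais, Ellenberg and Zureick-Brown
\cite{CEZ} studied heuristically how often a curve of large genus over a fixed
finite field is ordinary. For hyperelliptic curves in characteristic $3$, where
the Hasse--Witt matrix is linear in the coefficients of the equation, the
distribution of its rank was found by Garton, Thunder and Weir \cite{GTW}. For
elliptic curves over $K$ one can also count Selmer elements by means of genus one
models, as de Jong \cite{dJ} does for the prime $3$, but such parametrizations
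are not available beyond the prime $5$. To our knowledge, there was no field $K$
of characteristic $p>5$ over which a positive proportion of elliptic curves was
known to have $\mu=0$.

Here we prove such a result in every odd characteristic, provided the constant
field is large enough. Let $g$ be the genus of $C$. An elliptic curve of height
$n$ is given by a Weierstrass equation whose coefficients are sections of powers
of a line bundle $L$ of degree $n$ on $C$. Such an equation $\ba$ has a Hasse
invariant $A(\ba)$, a section of $L^{p-1}$, and hence a Hasse--Witt operator
\[
\Phi_{\ba}\,:\,H^{1}(C,L^{-1})\rightarrow H^{1}(C,L^{-1}),\qquad
\alpha\mapsto A(\ba)\alpha^{p}.
\]
Precise definitions are in section \ref{sec:curves}. As usual we count
isomorphism classes of elliptic curves with weight $1/\#\Aut(E)$. Put
$c_{p}=(4p)^{p}$. We prove:

\begin{thm*}
Let $p$ be odd, let $q\geq\max\left(g^{2},(18c_{p})^{2}\right)$ and let
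$n\geq126g+2$.

1) (Theorem \ref{thm:main}) Among the elliptic curves over $K$ of height $n$, the
proportion that have an ordinary $L$-function and $\mu$-invariant zero is at least
\[
1-\frac{1}{q}-\frac{18c_{p}}{q^{3/2}}\;\geq\;1-\frac{2}{q}.
\]

2) (Theorem \ref{thm:moment}) For every line bundle $L$ of degree $n$, the
average of $\#\ker\Phi_{\ba}$ over all Weierstrass equations $\ba$ attached to
$L$ differs from $2$ by at most $17c_{p}q^{-1/2}$.
\end{thm*}

The point is that neither the condition on $q$ nor the error terms depend on $n$.

The paper is organized as follows. Section \ref{sec:curves} recalls Weierstrass
equations and the relation between $\Phi_{\ba}$, the slopes of the $L$-function
and $\mu$. To prove part 2) we fix a class $\alpha$ and detect the equation
$A(\ba)\alpha^{p}=0$ with additive characters. The relevant measure of complexity
of $\alpha$ is its rank $s$, the least number of poles of a principal part
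representing it. There are $O(q^{2s})$ classes of rank $s$, so the character sums
must save more than $q^{2s}$. The Hasse invariant has degree about $p/6$ in the
coefficient $a_{6}$, so the saving per pole decays like $1/p$. But $\alpha^{p}$
has $p$ times as many poles as $\alpha$. The two effects cancel, and leave a
saving of $q^{5s/2}$ for every $p$.

Section \ref{sec:functionals} contains the geometry needed for this, the main
step being a bound for the singular locus of the form $z\mapsto\xi(z^{k})$, where
$\xi$ is a linear functional. The idea of combining Katz's estimate for singular
exponential sums \cite{Kat2} with a tangent space computation for this locus is
due to Sawin \cite{Saw}, in his work on Waring's problem over $\Fq[t]$.
Proposition \ref{prop:sing} is a version of his argument for an arbitrary curve.
Describing the arcs of the circle method on a curve by divisors on which a
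functional is supported follows Hase-Liu \cite{HL}. In section \ref{sec:sums} we
bound the character sums and deduce the theorem. We end with the case $p=2$,
where the answer is different.

We should be clear about what is not proved. The lower bound on $q$ is very
large, and we have no result for small $q$. We also do not show that the
proportion of curves with $\mu=0$ tends to $1$ with $n$. We would not expect
ordinarity alone to give this, since it has local obstructions (Remark
\ref{rem:local}), while $\mu=0$ is a much weaker condition. Finally, the method
needs the number of coefficients (about $6n$ for $a_{6}$) to be several times the
size of the Hasse--Witt matrix (about $n$). For this reason it does not apply as
it stands to hyperelliptic curves, or to families of quadratic twists.

\section{The elliptic curves and their Hasse--Witt operators\label{sec:curves}}

We fix a smooth, projective, geometrically connected curve $C$ of genus $g$ over
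$\Fq$, where $q=p^{\nu}$, with function field $K$ and canonical bundle $\Omega$.
We write $H^{i}(M)$ for $H^{i}(C,M)$. Divisors and line bundles are defined over
$\Fq$ unless we say otherwise, and $\Avg$ denotes an average over a finite set.
Except in section \ref{sub:two} we assume that
\begin{equation}
p\text{ is odd},\qquad q\geq\max\left(g^{2},(18c_{p})^{2}\right),\qquad
n\geq126g+2,\label{eq:standing}
\end{equation}
where $c_{p}=(4p)^{p}$.

\subsection{Weierstrass equations\label{sub:weierstrass}}

Let $L$ be a line bundle of degree $n$. We denote by $\cW(L)$ the vector space of
equations
\[
y^{2}=x^{3}+a_{2}x^{2}+a_{4}x+a_{6},\qquad a_{i}\in H^{0}(L^{i}),
\]
where we require $a_{2}=0$ if $p\geq5$, and we write $\ba=(a_{2},a_{4},a_{6})$.
We call $\ba$ minimal if its discriminant is nonzero and the equation is minimal
at every closed point of $C$.

The height of an elliptic curve $E/K$ is the degree of its Hodge bundle, that is,
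one twelfth of the degree of its minimal discriminant. If $E$ has Hodge bundle
$L$, then it is defined by a minimal element of $\cW(L)$ (for $p=3$ this uses
$H^{1}(L^{2})=0$). The minimal equations of $E$ form one orbit under the group of
substitutions $(x,y)\mapsto(u^{2}x+t,u^{3}y)$, where $u\in\Fq^{\times}$ and
$t\in H^{0}(L^{2})$, with $t=0$ if $p\geq5$. The stabilizer is $\Aut(E)$. Thus
counting the curves with Hodge bundle $L$ with weight $1/\#\Aut(E)$ is the same,
up to a constant factor, as counting minimal elements of $\cW(L)$.

\subsection{The Hasse invariant}

The Hasse invariant $A(\ba)\in H^{0}(L^{p-1})$ is the coefficient of $x^{p-1}$ in
$(x^{3}+a_{2}x^{2}+a_{4}x+a_{6})^{(p-1)/2}$. It equals $a_{2}$ if $p=3$. If
$p\geq5$, the multinomial theorem shows that it is a linear combination of the
monomials $a_{4}^{i}a_{6}^{j}$ with $4i+6j=p-1$, each of which has a nonzero
coefficient. We will view it as a polynomial in one distinguished coefficient
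$z=a_{w}$. Define $w$, $k$ and $\epsilon$ by
\[
\begin{array}{c|ccc}
 & w & k & \epsilon\\
\hline
p=3 & 2 & 1 & 0\\
p=5 & 4 & 1 & 0\\
p\equiv1\bmod6 & 6 & (p-1)/6 & 0\\
p\equiv5\bmod6,\ p\geq11 & 6 & (p-5)/6 & 1
\end{array}
\]
Then for some $c\in\mathbb{F}_{p}^{\times}$ we have
\begin{equation}
A(\ba)=c\,a_{4}^{\epsilon}z^{k}+(\text{terms of degree less than }k\text{ in }z),
\label{eq:top}
\end{equation}
and in all cases
\begin{equation}
wk+4\epsilon=p-1,\qquad6(k-1)<p,\qquad p+5(k-1)\leq(2w-1)k.\label{eq:numerics}
\end{equation}

Put $V=H^{1}(L^{-1})$ and $h=\dim V=n+g-1$. Raising to the $p$-th power gives an
additive map $V\rightarrow H^{1}(L^{-p})$, and we define
$\Phi_{\ba}:V\rightarrow V$ by $\Phi_{\ba}(\alpha)=A(\ba)\alpha^{p}$. This map is
semilinear over $\Fq$, so its kernel is an $\Fq$-subspace.

\subsection{Slopes and the $\mu$-invariant}

Let $E/K$ have height $n$. Since $n>0$ the curve is not constant, so its
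$L$-function is a polynomial $L(E,T)=\prod_{i}(1-\beta_{i}T)\in\mathbb{Z}[T]$. Its
slopes $\lambda_{i}$ are the $p$-adic valuations of the $\beta_{i}$, normalized
so that $q$ has valuation $1$. They lie in $[0,2]$ and are symmetric about $1$ by
the functional equation. We use the formula
\begin{equation}
\mu(E)=h-\sum_{\lambda_{i}<1}(1-\lambda_{i}).\label{eq:mu}
\end{equation}
It is the case of elliptic curves of a formula of Ulmer \cite{Ulm}, which is
proved for the $\mu$-invariant of any Jacobian in \cite{LLSTT}.

\begin{defn}
We say that $L(E,T)$ is ordinary if it has $h$ slopes equal to $0$ and $h$ slopes
equal to $2$, and all its other slopes are equal to $1$.
\end{defn}

\begin{prop}
\label{prop:slopes}Let $\ba\in\cW(L)$ be a minimal equation of $E$. If
$\Phi_{\ba}$ is injective, then $L(E,T)$ is ordinary and $\mu(E)=0$.
\end{prop}

\begin{proof}
Let $\pi:S\rightarrow C$ be the projective Weierstrass surface defined by $\ba$.
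Then $R^{1}\pi_{\ast}\cO_{S}=L^{-1}$, and Frobenius acts on this sheaf through
the Hasse invariant (see \cite[\S12.4]{KM}). Hence $H^{i}(S,\cO_{S})=H^{i}(\cO_{C})$
for $i=0,1$, and $H^{2}(S,\cO_{S})=V$ with Frobenius acting by $\Phi_{\ba}$.
Counting points fibre by fibre gives $Z(S,T)=Z(C,T)Z(C,qT)/L(E,T)$. Katz's
congruence formula \cite{Kat1} states that for a proper scheme $X$ over $\Fq$
\[
Z(X,T)\equiv\prod_{i}\det\left(1-TF^{\nu}\mid H^{i}(X,\cO_{X})\right)^{(-1)^{i+1}}
\pmod p,
\]
where $F$ is the absolute Frobenius. Applying this to $S$ and to $C$ we obtain
\begin{equation}
L(E,T)\equiv\det\left(1-T\Phi_{\ba}^{\nu}\mid V\right)\pmod p.\label{eq:cong}
\end{equation}
If $\Phi_{\ba}$ is injective, the right hand side has degree $h$, so exactly $h$
slopes are $0$. Since $\mu(E)\geq0$, formula (\ref{eq:mu}) shows that $\mu(E)=0$
and that no slope lies in $(0,1)$. The symmetry of the slopes gives the rest.
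\end{proof}

\section{Linear functionals and singular loci\label{sec:functionals}}

\subsection{Principal parts and rank}

Let $M$ be a line bundle of degree $m$. By Serre duality, linear functionals on
$H^{0}(M)$ are the same as elements of $H^{1}(\Omega M^{-1})$. A principal part
$\rho$ of $\Omega M^{-1}$ is a section of $\Omega M^{-1}(Z)/\Omega M^{-1}$ for
some effective divisor $Z$, and the smallest possible $Z$ is its polar divisor.
It represents the functional
\[
u\mapsto\Res(\rho u),
\]
where $\Res$ is the sum over all closed points of the residues, traced down to
$\Fq$. The long exact cohomology sequence gives two facts. First, a functional is
represented by a principal part with polar divisor at most $Z$ if and only if it
vanishes on $H^{0}(M(-Z))$. Second, a principal part represents zero if and only
if it is the principal part of a rational section of $\Omega M^{-1}$. Both remain
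true after any extension of the constant field.

\begin{defn}
The rank of a functional on $H^{0}(M)$ is the least degree of the polar divisor
of a principal part representing it.
\end{defn}

\begin{lem}
\label{lem:rank}Let $\xi$ be a functional on $H^{0}(M)$ of rank $r$.

1) If $m\geq4g$, then $r\leq m/2+1$.

2) If $\xi$ is represented by a principal part whose polar divisor has degree
$e$, then
\[
r\geq\min(e,\,m-2g+2-e).
\]
\end{lem}

\begin{proof}
1) A curve over a finite field has line bundles of every degree. Choose one, $M'$,
of degree $d=\lfloor m/2\rfloor+1$. Both $d$ and $m-d$ are at least $2g-1$, and
$d>m-d$, so $\dim H^{0}(M')>\dim H^{0}(MM'^{-1})$. Hence there is a nonzero
$\sigma\in H^{0}(M')$ such that $\xi$ vanishes on
$\sigma H^{0}(MM'^{-1})=H^{0}(M(-\dv\sigma))$.

2) Let $\rho$ and $\rho'$ represent $\xi$, with polar divisors $Z$ and $Z'$ of
degrees $e$ and $r$. Then $\rho-\rho'$ is the principal part of a global section
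of $\Omega M^{-1}(Z+Z')$. If $r<m-2g+2-e$ this bundle has negative degree, so
$\rho=\rho'$ and $r=e$.
\end{proof}

\subsection{Counting divisors and sections}

\begin{lem}
\label{lem:count}1) There are at most $8q^{s}$ effective divisors of degree $s$ on
$C$.

2) Let $M$ have degree $m\geq8g$ and let $J$ be an effective divisor. The
proportion of $\sigma\in H^{0}(M)$ such that $\sigma\neq0$ and $\dv\sigma\geq J$
is at most $q^{-5\deg(J)/6}$.
\end{lem}

\begin{proof}
1) The number in question is the coefficient of $T^{s}$ in $Z(C,T)$. By the
Riemann hypothesis for $C$ it is at most
$q^{s}(1+q^{-1/2})^{2g}(1-q^{-1})^{-1}$. This is less than $8q^{s}$ because
$q\geq g^{2}$ and $q\geq100$.

2) We may assume $\deg J\leq m$. If $\deg J\leq m-2g+1$, then $H^{0}(M(-J))$ has
codimension $\deg J$ in $H^{0}(M)$. Otherwise $\deg J>6g$. As
$\dim H^{0}(M(-J))\leq m-\deg J+1$, the codimension is then at least
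$\deg J-g\geq5\deg(J)/6$.
\end{proof}

\begin{lem}
\label{lem:minimal}The proportion of elements of $\cW(L)$ that are not minimal is
at most $q^{-2}$.
\end{lem}

\begin{proof}
The spaces $H^{0}(L^{i})$ for $i=2,4,6$ have dimension at least $5$. Discard the
equations with $a_{4}=0$, and if $p=3$ also those with $a_{2}=0$. For each
remaining pair $(a_{2},a_{4})$ the discriminant vanishes for at most two values
of $a_{6}$, which we discard too. So far we have removed a proportion at most
$4q^{-5}$.

Suppose that a remaining equation is not minimal at the closed point $P$. If
$p\geq5$ then $\dv a_{4}\geq4P$. If $p=3$, there is a $t$, integral at $P$, such
that $a_{2}$ and $a_{4}+2ta_{2}$ vanish at $P$ to orders at least $2$ and $4$.
Thus $\dv a_{2}\geq2P$ and $\dv a_{4}\geq2P$. In both cases Lemma
\ref{lem:count} bounds the proportion of such equations by $q^{-10\deg(P)/3}$.
The total is at most $4q^{-5}+8\sum_{s\geq1}q^{-7s/3}\leq q^{-2}$.
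\end{proof}

\subsection{The singular locus}

\begin{prop}
\label{prop:sing}Let $k\geq2$ be an integer with $6(k-1)<p$, let $M$ be a line
bundle of degree $N\geq2g$, and let $\xi$ be a functional on $H^{0}(M^{k})$ of
rank $r$. Let $\Sigma$ be the closed subset of the affine space
$H^{0}(M)\otimes\Fqbar$ consisting of those $z$ such that $\xi(z^{k-1}u)=0$ for
all $u\in H^{0}(M)$. Then
\[
\codim\Sigma\geq\min\left(\frac{r}{k-1},\ \frac{3N}{7}-4g\right).
\]
\end{prop}

\begin{proof}
Represent $\xi$ by a principal part $\rho$ with polar divisor $Z$ of degree $r$.
By Lemma \ref{lem:rank} we have $r\leq kN/2+1$. If $z$ is a point of $\Sigma$
with values in a field $F\supseteq\Fqbar$, then $\rho z^{k-1}$ represents the
zero functional on $H^{0}(C_{F},M)$. It is therefore the principal part of a
section
\[
v=v(z)\in H^{0}\left(C_{F},\Omega M^{-1}(Z)\right),
\]
which is unique because $\Omega M^{-1}$ has negative degree. Let $\Sigma'$ be an
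irreducible component of $\Sigma$ and let $z_{0}$ be a geometric generic point of
$\Sigma'$.

Suppose first that $v(z_{0})=0$. Then $z_{0}^{k-1}$ vanishes on $Z$, so $\Sigma'$
lies in the space of sections vanishing on the divisor $\lceil Z/(k-1)\rceil$. By
Riemann--Roch this space has codimension at least $\min(r/(k-1),N-2g+1)$, which
suffices.

Now suppose that $v(z_{0})\neq0$. Then $z_{0}\neq0$. Write
$\dv z_{0}=\sum m_{i}P_{i}$ with distinct geometric points $P_{i}$, and let $F$
be the field generated over $\Fqbar$ by the coordinates of the $P_{i}$. Some
nonzero scalar multiple $z$ of $z_{0}$ is defined over $F$. Thus
\begin{equation}
\dim\Sigma'\leq1+d,\label{eq:trdeg}
\end{equation}
where $d$ is the transcendence degree of $F$ over $\Fqbar$. As $\Sigma$ is a
cone, $z$ lies in $\Sigma(F)$, and $v=v(z)$ is nonzero and defined over $F$.

The derivations $D$ of $F$ over $\Fqbar$ form an $F$-vector space of dimension
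$d$. They act, through the coefficients, on rational sections over $C_{F}$ of any
line bundle that comes from $C$. Since $\rho$ is defined over $\Fq$, the section
$Dv$ has principal part $(k-1)\rho z^{k-2}Dz$. Hence
\[
\omega_{D}=z\,Dv-(k-1)\,v\,Dz
\]
has no poles, so it lies in $H^{0}(C_{F},\Omega)$. The map
$D\mapsto\omega_{D}$ is $F$-linear, and its kernel $\mathcal{D}$ has dimension at
least $d-g$. For $D\in\mathcal{D}$ we have an equality of rational functions
\begin{equation}
\frac{Dv}{v}=(k-1)\frac{Dz}{z}.\label{eq:dlog}
\end{equation}

Choose a separating element $\tau$ of the function field $\Fqbar(C)$. Consider an
index $i$ such that $P_{i}$ is not defined over $\Fqbar$, and put
$\tau_{i}=\tau(P_{i})\in F$. Then $\tau-\tau_{i}$ is a uniformizer at $P_{i}$. Let
$e_{i}\geq0$ be the order of vanishing of $v$ at $P_{i}$. The polar parts of
$Dv/v$ and $Dz/z$ at $P_{i}$ are $-e_{i}D\tau_{i}/(\tau-\tau_{i})$ and
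$-m_{i}D\tau_{i}/(\tau-\tau_{i})$, so (\ref{eq:dlog}) gives
\[
\left(e_{i}-(k-1)m_{i}\right)D\tau_{i}=0.
\]
Let $I$ be the set of these indices $i$ for which
$e_{i}\equiv(k-1)m_{i}\bmod p$. The field $F$ is separable algebraic over the
subfield generated by all the $\tau_{i}$, so a derivation is determined by its
values on them. An element of $\mathcal{D}$ kills $\tau_{i}$ for $i\notin I$.
Therefore
\begin{equation}
d-g\leq\#I.\label{eq:I}
\end{equation}

It remains to bound $\#I$. Let $U$ be the sum of the $m_{i}$ over those $i\in I$
with $m_{i}\leq6$. For such $i$ we have $(k-1)m_{i}<p$, so the congruence forces
$e_{i}\geq(k-1)m_{i}$. The section $v$ has $r+2g-2-N$ zeros in all, whence
\[
U\leq\frac{r+2g-2-N}{k-1}\leq\frac{(k-2)N/2+2g-1}{k-1}\leq\frac{N}{2}+2g.
\]
The other $i\in I$ have $m_{i}\geq7$, and $\sum m_{i}=N$. So
\[
\#I\leq U+\frac{N-U}{7}\leq\frac{4N+12g}{7}.
\]
Since $\dim H^{0}(M)=N+1-g$, the inequalities (\ref{eq:trdeg}) and (\ref{eq:I})
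now give $\codim\Sigma'\geq(3N-26g)/7\geq3N/7-4g$.
\end{proof}

\section{Exponential sums and ordinarity\label{sec:sums}}

Fix a nontrivial additive character $\psi$ of $\Fq$. We will use the following
estimate of Katz, in which the explicit constant goes back to Bombieri
\cite{Bom}.

\begin{thm}
\label{thm:katz}(\cite[Thm 4]{Kat2}) Let $f$ be a polynomial in $d$ variables over
$\Fq$ of degree at most $k$, where $k\geq2$ is prime to $p$. Let $f_{k}$ be its
homogeneous part of degree $k$, and let $\kappa$ be the codimension in
$\mathbb{A}^{d}$ of the common zero locus of the partial derivatives of $f_{k}$.
Then
\[
\left|\Avg_{z\in\Fq^{d}}\psi(f(z))\right|\leq(4k+5)^{d}q^{-\kappa/2}.
\]
\end{thm}

If $f_{k}=0$ then $\kappa=0$ and the statement is trivial.

\subsection{The sums attached to a cohomology class}

Fix $L$ of degree $n$. We view $V=H^{1}(L^{-1})$ as the space of functionals on
$H^{0}(\Omega L)$ and write $\langle\eta,\alpha\rangle$ for the pairing. Let
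$\alpha\in V$ be nonzero, of rank $s\geq1$. Represent it by a principal part
$\rho$ of $L^{-1}$ with polar divisor $Z$ of degree $s$. By Lemma \ref{lem:rank},
\begin{equation}
s\leq n/2+g.\label{eq:s}
\end{equation}
The class $\alpha^{p}$ is represented by $\rho^{p}$, whose polar divisor is
exactly $pZ$. For $\eta\in H^{0}(\Omega L)$ we have
\begin{equation}
\langle\eta,\Phi_{\ba}(\alpha)\rangle=\Res\left(\eta A(\ba)\rho^{p}\right).
\label{eq:phase}
\end{equation}

\begin{prop}
\label{prop:sum}Fix $\eta$ and all coefficients of $\ba$ other than $z=a_{w}$, and
assume that $\gamma=\eta a_{4}^{\epsilon}$ is nonzero. Let $e$ be the degree of the
polar divisor of $\gamma\rho^{p}$. Then
\[
\left|\Avg_{z\in H^{0}(L^{w})}\psi\left(\langle\eta,\Phi_{\ba}(\alpha)\rangle\right)
\right|\leq p^{ps}q^{-5e/(2p)}.
\]
\end{prop}

\begin{proof}
Let $f(z)$ be the polynomial (\ref{eq:phase}). By (\ref{eq:top}) its homogeneous
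part of degree $k$ is $c\,\xi(z^{k})$, where $\xi$ is the functional on
$H^{0}(L^{wk})$ represented by $\gamma\rho^{p}$. Let $r$ be the rank of $\xi$.
Note that $e\leq ps$. By (\ref{eq:numerics}), (\ref{eq:s}) and
(\ref{eq:standing}),
\[
\left(p+5(k-1)\right)s\leq(2w-1)k\left(\frac{n}{2}+g\right)\leq
wkn-\frac{kn}{2}+11kg<wkn-2g+2.
\]
Thus $wkn-2g+2-e>5(k-1)s$, and part 2) of Lemma \ref{lem:rank} shows that
\begin{equation}
r\geq e\qquad\text{or}\qquad r>5(k-1)s.\label{eq:r}
\end{equation}

If $k=1$, the average vanishes unless $\xi=0$. In that case $r=0$, so $e=0$ by
(\ref{eq:r}), and the asserted bound is trivial.

Now let $k\geq2$, so that $w=6$ and $p\geq13$. The partial derivatives of
$\xi(z^{k})$ vanish exactly on the set $\Sigma$ of Proposition \ref{prop:sing},
for $M=L^{6}$ and $N=6n$. By (\ref{eq:r}) and the inequality $5(k-1)<p$,
\[
\frac{r}{k-1}\geq\min\left(\frac{e}{k-1},5s\right)\geq\frac{5e}{p}.
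\]
Since $n\geq126g$, we also have
\[
\frac{3N}{7}-4g=\frac{18n}{7}-4g\geq5\left(\frac{n}{2}+g\right)\geq5s\geq\frac{5e}{p}.
\]
Hence $\codim\Sigma\geq5e/p$.

By (\ref{eq:phase}), $f(z)$ depends only on the restriction of $z$ to the
subscheme $pZ$, and this remains true over $\Fqbar$. So $f$ comes from a
polynomial on the quotient $H^{0}(L^{6})/H^{0}(L^{6}(-pZ))$, which has dimension
at most $ps$. Passing to this quotient changes neither the average nor the
codimension of $\Sigma$. We conclude by Theorem \ref{thm:katz}, since
$4k+5\leq p$.
\end{proof}

Next we average over the remaining variables. The zeros of $\gamma$ may cancel
some poles of $\rho^{p}$, but this is rare enough to cost only a factor
$4^{ps}$.

\begin{prop}
\label{prop:prob}Let $\lambda\in\Fq$, and let $\delta(\alpha)$ be the proportion of
$\ba\in\cW(L)$ such that $\Phi_{\ba}(\alpha)=\lambda\alpha$. Then
\[
\left|\delta(\alpha)-q^{-h}\right|\leq c_{p}^{s}\,q^{-5s/2}+q^{-(4n+1-g)}.
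\]
\end{prop}

\begin{proof}
By orthogonality of characters,
\[
\delta(\alpha)=\Avg_{\eta\in H^{0}(\Omega L)}\psi\left(-\lambda\langle\eta,\alpha
\rangle\right)\Avg_{\ba\in\cW(L)}\psi\left(\langle\eta,\Phi_{\ba}(\alpha)\rangle\right).
\]
The term $\eta=0$ contributes $q^{-h}$. If $\epsilon=1$, the terms with
$\eta\neq0$ and $a_{4}=0$ contribute at most $q^{-(4n+1-g)}$ in absolute value.
Proposition \ref{prop:sum} applies to all the other terms.

For a nonzero section $\sigma$ of a line bundle, let $j(\sigma)$ be the degree of
the largest divisor $J$ with $J\leq pZ$ and $J\leq\dv\sigma$. In Proposition
\ref{prop:sum} we have $e=ps-j(\gamma)$, and if $\epsilon=1$ then
$j(\gamma)\leq j(\eta)+j(a_{4})$. So the remaining terms contribute at most
\[
p^{ps}q^{-5s/2}\,B(\Omega L)\,B(L^{4})^{\epsilon},\qquad\text{where}\qquad
B(M)=\frac{1}{\#H^{0}(M)}\sum_{0\neq\sigma\in H^{0}(M)}q^{5j(\sigma)/(2p)}.
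\]
Both $\Omega L$ and $L^{4}$ have degree at least $8g$. Since $p\geq3$, Lemma
\ref{lem:count} gives for either bundle
\[
B(M)\leq\sum_{0\leq J\leq pZ}q^{5\deg(J)/(2p)}\,q^{-5\deg(J)/6}\leq
\#\{J\mid0\leq J\leq pZ\}\leq2^{ps}.
\]
The result follows, as $p^{ps}4^{ps}=c_{p}^{s}$.
\end{proof}

\subsection{The average size of the kernel}

\begin{thm}
\label{thm:moment}Assume (\ref{eq:standing}). For every line bundle $L$ of degree
$n$ and every $\lambda\in\Fq$,
\[
\left|\Avg_{\ba\in\cW(L)}\#\ker(\Phi_{\ba}-\lambda)-2\right|\leq
\frac{17c_{p}}{\sqrt{q}}.
\]
\end{thm}

\begin{proof}
The average equals $1+\sum_{\alpha\neq0}\delta(\alpha)$. For an effective divisor
$Z$ of degree $s$ there are $q^{s}$ principal parts with polar divisor at most
$Z$. By Lemma \ref{lem:count} there are therefore at most $8q^{2s}$ classes of
rank $s$. Sum Proposition \ref{prop:prob} over the $q^{h}-1$ nonzero classes. The
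main terms, together with $\alpha=0$, give $2-q^{-h}$. So the left hand side of
the inequality is at most
\[
q^{-h}+q^{h-(4n+1-g)}+8\sum_{s\geq1}\left(\frac{c_{p}}{\sqrt{q}}\right)^{s}\leq
\frac{2}{q}+\frac{16c_{p}}{\sqrt{q}}\leq\frac{17c_{p}}{\sqrt{q}}.\qedhere
\]
\end{proof}

\subsection{Ordinarity for most curves, the case of odd $p$}

\begin{thm}
\label{thm:main}Assume (\ref{eq:standing}). Among the elliptic curves $E/K$ of
height $n$, counted with weight $1/\#\Aut(E)$, the proportion for which $L(E,T)$
is ordinary and $\mu(E)=0$ is at least $1-q^{-1}-18c_{p}q^{-3/2}$. The same holds
among the curves with any given Hodge bundle $L$ of degree $n$.
\end{thm}

\begin{proof}
It suffices to prove the last statement. If $\Phi_{\ba}$ is not injective, its
kernel has at least $q-1$ nonzero elements. By Theorem \ref{thm:moment} with
$\lambda=0$, this happens for a proportion at most $(1+17c_{p}q^{-1/2})/(q-1)$ of
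$\cW(L)$. By Lemma \ref{lem:minimal}, the proportion among the minimal equations
is at most
\[
\frac{1+17c_{p}q^{-1/2}}{(q-1)(1-q^{-2})}\leq
\frac{1}{q}\left(1+\frac{17c_{p}}{\sqrt{q}}\right)\left(1+\frac{2}{q}\right)\leq
\frac{1}{q}+\frac{18c_{p}}{q^{3/2}}.
\]
Now apply Proposition \ref{prop:slopes} and the discussion in section
\ref{sub:weierstrass}.
\end{proof}

\begin{rem}
\label{rem:local}1) Suppose that $A(\ba)$ vanishes to order at least $p$ at a closed
point $P$ of degree less than $n$. A principal part of $L^{-1}$ with polar divisor
$P$ defines a nonzero class in $V$, and $\Phi_{\ba}$ kills this class. By
(\ref{eq:cong}), the $L$-function is then not ordinary. This is the local
obstruction mentioned in the introduction.

2) The case $\lambda=1$ of Theorem \ref{thm:moment} also has an arithmetic
meaning. If $p$ divides the value of $L(E,T)$ at $T=1$, then
$\ker(\Phi_{\ba}^{\nu}-1)\neq0$ by (\ref{eq:cong}). By Galois descent
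$\Phi_{\ba}$ then has a nonzero fixed vector, and so at least $p-1$ of them.
Arguing as above, this happens for a proportion at most
$(1+18c_{p}q^{-1/2})/(p-1)$ of the curves of height $n$.
\end{rem}

\subsection{The case $p=2$\label{sub:two}}

We now drop the assumptions (\ref{eq:standing}) and let $q$ be any power of $2$.
Let $E/K$ have height $n\geq2$ and Hodge bundle $L$. Its Hasse invariant $A$ is a
section of $L$ itself. Proposition \ref{prop:slopes} and the congruence
(\ref{eq:cong}) hold, with the same proof, for the operator
$\Phi(\alpha)=A\alpha^{2}$. In particular $L(E,T)$ is ordinary if and only if
$\Phi$ is bijective. This can be decided directly.

\begin{prop}
If $p=2$, then $L(E,T)$ is ordinary if and only if the curve $C$ is ordinary and
$A$ is a nonzero section with reduced divisor.
\end{prop}

\begin{proof}
If $A=0$ then $\Phi=0$, while $h>0$. Otherwise let $Z=\dv A$. Multiplication by
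$A$ identifies $L^{-1}$ with the ideal sheaf $\cO_{C}(-Z)$, and $\Phi$ with the
Frobenius of its cohomology. There is a Frobenius-equivariant exact sequence of
finite groups
\[
0\rightarrow H^{0}(\cO_{Z})/\Fq\longrightarrow H^{1}(\cO_{C}(-Z))\longrightarrow
H^{1}(\cO_{C})\rightarrow0.
\]
Frobenius is bijective on the first term if and only if $Z$ is reduced, and on
the last if and only if $C$ is ordinary.
\end{proof}

\begin{rem}
Over a non-ordinary curve in characteristic $2$, no elliptic curve of height at
least $2$ has an ordinary $L$-function. So the statement about ordinarity in
Theorem \ref{thm:main}, which holds whatever the Newton polygon of $C$, really
needs $p$ to be odd.
\end{rem}

\end{document}
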